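# The Sine$_\beta$ process in Bernstein spaces: exact excess, an integral test, and failure of hereditary completeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the excess of the Sine$_\beta$ process in the Bernstein space $\mathcal B^p$ for all $\beta>0$ and all $0<p\le\infty$, including every critical case. For weights at the critical power, uniqueness is decided by Kolmogorov's integral test. We also show that, for every $\beta>0$, the complete and minimal exponential system obtained by removing the excess is almost surely not hereditarily complete. For $\beta=2$ this disproves a conjecture of Bufetov.

## 1. Introduction

Let $X$ be the Sine$_\beta$ process of intensity one, the microscopic limit of the circular $\beta$-ensemble [KS]. For a weight $w>0$, let $\mathcal B^p_w$ be the space of entire functions $f$ of exponential type at most $\pi$ with $wf\in L^p(\mathbb R)$. Write $\mathcal B^p$ when $w=1$, and $PW=\mathcal B^2$.

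The set $X$ has *excess* $j$ in a space if removing any $j$ points leaves a uniqueness set, while removing any $j+1$ points does not. Throughout, $k=\lfloor\sqrt{2/\beta}\rfloor$.

### Previous results

- For $\beta=2$, Ghosh [Gh] proved that $X$ is a uniqueness set for $PW$, and Bufetov [Bu1] proved that its excess is $1$.
- Bourgade, Sodin and Zeitouni [BSZ] proved that the excess in $PW$ is $k$ for every $\beta>0$.
- Gorbunov [Go] treated $\mathcal B^p$ for $\beta\le2$ and $m(\beta)<p<\infty$, where $m(\beta)=\beta(k+1)-\sqrt{\beta^2(k+1)^2-2\beta}$. He showed that the excess is $k$ if $\sqrt{2/\beta}\notin\mathbb N$, and is either $k-1$ or $k$ otherwise.

To my knowledge these are the best results available.

### New results

Put
$$
\sigma(p)=\begin{cases}\dfrac1p+\dfrac p{2\beta},&0<p\le\sqrt{2\beta},\\[2mm] \sqrt{2/\beta},&\sqrt{2\beta}\le p\le\infty.\end{cases}
$$

**Theorem 1.** *Let $\beta>0$. Almost surely, for all $p\in(0,\infty]$ simultaneously, the excess of $X$ in $\mathcal B^p$ is $\lfloor\sigma(p)\rfloor$.*

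Since $\lfloor\sigma(2)\rfloor=k$, this contains the results above. Since $\sigma(m(\beta))=k+1$, it also shows that Gorbunov's threshold is sharp.

**Theorem 2.** *Let $\beta>0$ and $0<p\le\infty$. Let $X_j$ be $X$ with any $j\ge0$ points removed.*

*(a) For $w=(1+|x|)^{-s}$, almost surely $X_j$ is a uniqueness set for $\mathcal B^p_w$ if and only if $j+s\le\sigma(p)$.*

*(b) Let $j+s=\sigma(p)$. Let $\phi$ be continuous and nondecreasing with $2\le\phi(t)\le2+t^{1/4}$, and set*
$$
w(x)=(1+|x|)^{-s}\exp\big(-\phi(t)\sqrt{t/\beta}\big),\qquad t=\log^+|x|.
$$
*Then almost surely $X_j$ is a uniqueness set for $\mathcal B^p_w$ if and only if*
$$
\int_1^\infty\phi(t)e^{-\phi(t)^2/2}\,\frac{dt}t=\infty .
$$

Now let $\Lambda$ be a minimal uniqueness set for $PW$. Let $\kappa_\lambda$ be the reproducing kernels, and let $g_\lambda\in PW$ satisfy $g_\lambda(\mu)=\delta_{\lambda\mu}$ on $\Lambda$. The set $\Lambda$ is *hereditarily complete* if $\{g_\lambda\}_{\Lambda_1}\cup\{\kappa_\lambda\}_{\Lambda_2}$ is complete for every partition $\Lambda=\Lambda_1\sqcup\Lambda_2$. Equivalently, every function in $L^2(-\pi,\pi)$ lies in the closed span of the terms of its nonharmonic Fourier series $\sum c_\lambda e^{i\lambda t}$.

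Baranov, Belov and Borichev [BBB] constructed the first examples without this property; see also [BBK]. Bufetov [Bu1, Conjecture 1.2] conjectured that Sine$_2$ with one point removed is almost surely hereditarily complete.

**Theorem 3.** *Let $\beta>0$. Almost surely, for every choice of distinct $x_1,\dots,x_k\in X$, the minimal uniqueness set $X\setminus\{x_1,\dots,x_k\}$ is not hereditarily complete.*

These theorems rest on the following description of the entire function $G$ with zero set $X$ constructed in Section 2. Let $J_n=[e^n,e^{n+1}]$.

**Theorem 4.** *One can couple $G$ with a standard Brownian motion $B$ so that, for each $p\in(0,\infty]$, almost surely*
$$
\log\|G\|_{L^p(\pm J_n)}=\sigma(p)\,n+\beta^{-1/2}B_n+O(\log n).
$$
*The same holds for $G(\cdot+i)$.*

For $\beta=2$ these exponents are smaller than those announced in [Bu1, §1.3]. They agree with the bounds in [Go].

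**Sources of the methods.** The reduction of uniqueness to the growth of $G$ follows Levin [Le], as in [Bu2, BSZ, Go]. Separating the value $G(iR)$ is used in [Go], and working at a growing height is used in [BSZ]. The coupling is a scaling limit of the one of Chhaibi and Najnudel [CN]. The analytic cut-off in Section 5 is inspired by the analytic partitions of unity of Bourgain and Kislyakov [Ki].

**Notation.** We write $z=x+iy$, $\mathbb H=\{y>0\}$ and $\mathcal L(z)=\log(e+|z|)$. Constants in almost sure statements may be random.

## 2. A Gaussian coupling

Let $d(z,w)=|z-\bar w|^2/(4\operatorname{Im}z\operatorname{Im}w)$.

**Proposition 5.** *There is a probability space carrying a real entire function $G$, harmonic functions $U,V$ on $\mathbb H$, a holomorphic $\theta:\mathbb H\to\mathbb D$ and a $\sigma$-field $\mathcal F$ with the following properties. The zeros of $G$, counted with multiplicity, form a Sine$_\beta$ process, and:*

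*(a) $|G|=e^{\pi y+V}|1-\theta|$ on $\mathbb H$, and $|G(x+iy)|$ is nondecreasing in $y\ge0$;*

*(b) $U$ is centered Gaussian, $U(i)=0$, and $\beta\operatorname{Var}(U(z)-U(w))=\log d(z,w)$;*

*(c) $V(z)-V(w)=\mathbb E[U(z)-U(w)\mid\mathcal F]$;*

*(d) $\|U(z)-V(z)\|_q+\|\theta(z)\|_q\le Cq^4y^{-1/2}$ for all $q\ge2$, with norms in $L^q(\mathbb P)$.*

*Proof.* Let $\alpha_0,\alpha_1,\dots$ be independent and rotation invariant in $\mathbb D$, with $\mathbb P(|\alpha_j|^2>t)=(1-t)^{\beta(j+1)/2}$. Let $\eta$ be independent of them and uniform on the unit circle. For $|\zeta|=r<1$, write the Szegő recursion as
$$
b_0=\zeta,\qquad b_{j+1}=\zeta\,\frac{b_j-\bar\alpha_j}{1-\alpha_jb_j},\qquad M_n=\sum_{j<n}\log(1-\alpha_jb_j).
$$
Then $|b_j|\le r$ and $M_n$ is a martingale. We use two known facts.

- By [KN, Theorem 1 and Proposition B.2], $e^{M_{n-1}}(1-\eta b_{n-1})=\prod_{j=1}^n(1-\zeta e^{-2\pi it_j/n})$, where the angles $2\pi t_j/n$ form the circular $\beta$-ensemble.
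- By [CN, Proposition 3.1], $M_n$ converges almost surely, locally uniformly in $\mathbb D$, to a function $M$ with the law of $\sqrt{2/\beta}\sum_{l\ge1}N_l\zeta^l/\sqrt l$. Here the $N_l$ are independent standard complex Gaussians.

We estimate the rate of convergence. Burkholder's and Minkowski's inequalities give, for martingale differences $\Delta_j$ and $q\ge2$,
$$
\Big\|\sum\Delta_j\Big\|_q\le Cq\Big(\sum\|\Delta_j\|_q^2\Big)^{1/2}.\tag{1}
$$
The variable $E_j=-\log(1-|\alpha_j|^2)$ is exponential with mean $2/(\beta(j+1))$. Put $\tau_j=-\log(1-|\alpha_j|)$. Then $|\alpha_j|\le\tau_j\le E_j+\sqrt{E_j}$, so $\|\tau_j\|_q\le Cq/\sqrt{j+1}$.

For fixed $b\in\mathbb D$, the variable $(b-\bar\alpha_j)/(1-\alpha_jb)$ has mean $(1-\mathbb E|\alpha_j|^2)b$ and differs from $b$ by at most $4|\alpha_j|$. Hence
$$
b_{j+1}=\zeta(1-\mathbb E|\alpha_j|^2)b_j+\Delta_j,\qquad\|\Delta_j\|_q\le Cq/\sqrt{j+1},
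$$
with martingale differences $\Delta_j$. Iterating from $\lfloor j/2\rfloor$ to $j\ge1$ and using (1),
$$
\|b_j\|_q\le r^{j/2}+\frac{Cq^2}{\sqrt{j(1-r)}}\le\frac{C'q^2}{\sqrt{j(1-r)}}.\tag{2}
$$
Also $|\log(1-\alpha_jb_j)|\le\tau_j|b_j|$, and these two factors are independent. So (1) gives
$$
\|M-M_n\|_q\le\frac{Cq^4}{\sqrt{n(1-r)}}.\tag{3}
$$

Now put $\zeta=e^{2\pi iz/n}$ and $c_n=\operatorname{Re}M(e^{-2\pi/n})$. Define functions of $z$ by
$$
U_n=\operatorname{Re}M-c_n,\quad V_n=\operatorname{Re}M_{n-1}-c_n,\quad\theta_n=\eta b_{n-1},\quad G_n=e^{-c_n}\prod_j2\sin\frac{\pi(z-t_j)}n.
$$
They satisfy (a). The field $U_n$ is Gaussian. If $\zeta,\zeta'$ correspond to $z,w$, then
$$
\beta\operatorname{Var}(U_n(z)-U_n(w))=\log\frac{|1-\zeta\bar\zeta'|^2}{(1-|\zeta|^2)(1-|\zeta'|^2)}\longrightarrow\log d(z,w).
$$
Moreover $n(1-r)\to2\pi y$. Thus $U_n$ and $V_n$ have locally uniformly bounded second moments. Being harmonic, they are tight for locally uniform convergence. So is $\theta_n$, and by (a) so is $G_n$ on $\mathbb C$.

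Let $(G,U,V,\theta)$ be a subsequential limit in law. Properties (a), (b) and (d) follow, the last from (2), (3) and Fatou's lemma. Letting $y\to\infty$ in (d) shows that $\theta$ is almost surely not a unimodular constant. Hence $|\theta|<1$ and $G\not\equiv0$. By Hurwitz's theorem the zeros of $G$ have the Sine$_\beta$ law.

Finally, $\mathbb E[(U_n(z)-V_n(z))\,\psi(V_n-V_n(i))]=0$ for every bounded continuous functional $\psi$, by the martingale property. By (3) this identity passes to the limit. It gives (c), with $\mathcal F$ generated by $V-V(i)$. ∎

By (b), covariances of increments of $U$ are computed from the kernel $-\beta^{-1}\log|z-\bar w|$. By (c) and Jensen's inequality,
$$
\mathbb E\,e^{t(V(z)-V(w))}\le d(z,w)^{t^2/(2\beta)}\qquad(t\in\mathbb R).\tag{4}
$$

Call a harmonic function $h$ on $\mathbb H$ *tame* if, with $u(x)=h(x+i)$ and some constant $C$:

- (T1) $|h(z)|\le C\mathcal L(z)$ for $y\ge1$;
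- (T2) $|u'(x)|\le C\sqrt{\mathcal L(x)}$;
- (T3) $|I|^{-1}\int_I|u-u_I|\le C\sqrt{\max_I\mathcal L}$ for every bounded interval $I$, where $u_I$ is the mean of $u$ on $I$.

Tame functions form a vector space.

**Lemma 6.** *If $\varphi$ is holomorphic and zero-free on $\mathbb H$ with bounded argument, then $\log|\varphi|$ is tame. Almost surely, $\log|G|-\pi y$ is tame.*

*Proof.* A bounded argument gives $|\varphi'/\varphi|\le C/y$, which implies (T1) and (T2). The conjugate of a bounded function lies in BMO, which gives (T3). This applies to $1-\theta$, so it remains to treat $V$.

By (4), the integral $\iint_{y\ge1/2}e^{|V(z)-V(i)|}(1+|z|)^{-A}\,dx\,dy$ has finite mean for large $A$. Since $e^{|V-V(i)|}$ is subharmonic, (T1) follows.

For $m\in\mathbb Z$, the maximum of $|u'|$ on $[m,m+1]$ is at most a constant times the mean of $|V-V(m+i)|$ over $[m-1,m+2]\times[\frac12,\frac32]$. By (4) this mean has a Gaussian tail, uniformly in $m$. Borel–Cantelli gives (T2).

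Let $I=[a,b]$ have integer endpoints, and let $Y(x)=U(x+i)-U(a+i|I|)$ for $x\in I$. Then
$$
\beta\operatorname{Cov}(Y(x),Y(x'))=\log\frac{|I|}{|x-x'+2i|}+O(1).
$$
On $L^2(I,dx/|I|)$ the covariance operator has trace $O(\log(2+|I|))$. By Schur's test it has norm $O(1)$. Diagonalizing it, we get for a small fixed $c>0$
$$
\mathbb E\exp\Big(\frac c{|I|}\int_IY^2\Big)\le(2+|I|)^C.
$$
By (c) and Jensen's inequality, the same bound holds with $V$ in place of $U$. A union bound over such $I\subset[-N,N]$ and Borel–Cantelli give (T3) for these intervals. Other intervals are handled by enlargement if $|I|\ge1$, and by (T2) if $|I|<1$. ∎

In particular, by (T1) and monotonicity in $|y|$,
$$
|G(z)|\le e^{\pi|y|+C\mathcal L(z)}\ \ (z\in\mathbb C),\qquad|G(z)|\ge e^{\pi|y|-C\mathcal L(z)}\ \ (|y|\ge1).\tag{5}
$$

**Lemma 7.** *Almost surely the zeros of $G$ are simple, and consecutive zeros $\lambda<\lambda'$ satisfy $c(1+|\lambda|)^{-2}\le\lambda'-\lambda\le C\mathcal L(\lambda)$.*

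*Proof.* Consider the $n$-point ensemble on $\mathbb R/n\mathbb Z$. The successive gaps $a_1,\dots,a_n$, starting from a marked point, have density proportional to $\prod_{j<l}\sin^\beta(\pi(a_j+\dots+a_{l-1})/n)$ on a simplex. This density is log-concave. By Prékopa's theorem, so is $P(t)=\mathbb P(a_1>t)$.

Since $P(0)=1$, we have $P(t)\le P(\varepsilon)^{t/\varepsilon}$ for $t\ge\varepsilon$. Also $\int_0^\infty P=\mathbb Ea_1=1$. Therefore $1\le\varepsilon+\varepsilon/|\log P(\varepsilon)|$, so $1-P(\varepsilon)\le2\varepsilon$ for $\varepsilon\le\frac12$. Likewise $P(2)\le\frac12$, so $P(t)\le2^{-t/2}$ for $t\ge2$.

By rotation invariance, $(m,m+2)$ contains two points at distance less than $\varepsilon$ with probability at most $4\varepsilon$. The interval $[m,m+t]$ is empty with probability $\int_t^\infty P\le C2^{-t/2}$. Both events are open in the vague topology, counting multiplicities, so both bounds pass to the limit. Letting $\varepsilon\to0$ gives simplicity, and Borel–Cantelli gives the rest. ∎

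## 3. Proof of Theorem 4

We treat $J_n$; the proof for $-J_n$ is identical. Write $R=e^n$ and $\sigma=\sigma(p)$. Since $|G(x)|\le|G(x+i)|$, it suffices to bound $G(\cdot+i)$ from above and $G$ from below.

**The Brownian motion.** By (b), the increments of $\sqrt\beta\,U(ie^t)$ over a time $t$ have variance $2\log\cosh(t/2)$. By Pólya's criterion, $\log(1+e^{-|t|})$ is the covariance of a stationary Gaussian process $\Xi$. Take $\Xi$ independent of everything else. Then $B_t=\sqrt\beta\,U(ie^t)+\Xi_t-\Xi_0$ has increment variance exactly $|t|$, so its continuous version is a Brownian motion. Using (d) and Borel–Cantelli, almost surely
$$
U(iR)=\beta^{-1/2}B_n+O(\log n),\qquad V(iR)=\beta^{-1/2}B_n+O(\log n).\tag{6}
$$

**Upper bound.** Let $q=\min(p,\sqrt{2\beta})$, so that $q\sigma=1+q^2/(2\beta)$. Sum over the unit intervals $[m,m+1]$ meeting $J_n$. By (a) and subharmonicity of $e^{qV}$,
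$$
\|G(\cdot+i)\|_{L^p(J_n)}^q\le\sum_m\max_{x\in[m,m+1]}|G(x+2i)|^q\le C\int_{R-3}^{eR+3}\int_1^3e^{qV}\,dy\,dx.
$$
On this rectangle $d(z,iR)\le CR$. By (4), the right side times $e^{-qV(iR)}$ has mean at most $CR^{q\sigma}$. Markov's inequality, Borel–Cantelli and (6) give the upper bound.

**Lower bound for the Gaussian field.** Let $y_n=n^{10}$ and $\rho=(1-1/n)/2$. Let $m$ be the largest integer with $2^m\le Rn^{-12}$. For $\omega\in\{0,1\}^m$ put
$$
x_\omega=\tfrac32R+R\sum_{l=1}^m\omega_l\rho^l,\qquad z_\omega=x_\omega+iy_n,\qquad\Gamma_\omega=U(z_\omega)-U(x_\omega+iR).
$$
The points $x_\omega$ lie in $[\frac32R,\frac52R]$. If $\omega,\omega'$ first differ at place $l$, then
$$
t:=|x_\omega-x_{\omega'}|\ge R\rho^l/n\ge cR2^{-l}/n.
$$
So the points are $y_n$-separated for large $n$. From (b),
$$
\beta\operatorname{Cov}(\Gamma_\omega,\Gamma_{\omega'})=\log\frac{t^2+(R+y_n)^2}{|t+2iy_n|\,|t+2iR|}\le(l-1)\log2+\log n+C.
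$$
The same formula with $t=0$ gives $\beta\operatorname{Var}\Gamma_\omega=m\log2+v_n$, where $v_n=2\log n+O(1)$.

Let $Y_\omega$ be the binary branching random walk of depth $m$ with independent centered Gaussian steps of variance $(\log2)/\beta$. Let $N$ be an independent centered Gaussian of variance $v_n/\beta$, and put $\Gamma'_\omega=Y_\omega+N$. For large $n$, the field $\Gamma'$ has the same variances as $\Gamma$ and larger covariances.

We use two classical facts about $Y$.

- For $p<\sqrt{2\beta}$, the martingale $2^{-mp\sigma}\sum_\omega e^{pY_\omega}$ has an almost surely positive limit [Bi].
- $\max_\omega Y_\omega=\sqrt{2/\beta}\,m\log2+O(\log m)$ in probability [HS].

Hence, for each $p\in(0,\infty]$ and all large $m$, we have $\|e^Y\|_{\ell^p}\ge2^{m\sigma}m^{-C}$ with probability at least $\frac12$.

Apply this to the independent subtrees rooted at depth $\lceil\log_2n\rceil$, of which there are at least $n$. With probability $1-O(n^{-2})$, the variable $N$ and all positions at that depth exceed $-C\log n$. Thus, for some $C_0$,
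$$
\mathbb P\big(\|e^{\Gamma'}\|_{\ell^p}<R^\sigma n^{-C_0}\big)=O(n^{-2}).
$$

Slepian's inequality, averaged over independent random thresholds, gives $\mathbb E\prod\psi(\Gamma_\omega)\le\mathbb E\prod\psi(\Gamma'_\omega)$ for every nonincreasing $\psi:\mathbb R\to[0,1]$. Put $a=R^\sigma n^{-C_0-1}$. Take $\psi(s)=\exp(-(e^s/a)^p)$, or $\psi(s)=\mathbf 1_{e^s\le a}$ if $p=\infty$. This gives
$$
\mathbb P\big(\|e^{\Gamma}\|_{\ell^p}\le R^\sigma n^{-C_0-1}\big)=O(n^{-2}).\tag{7}
$$

**Lower bound for $G$.** Let $h=\log|G|-\pi y$. By (d) with $q=n$, the probability that $|U-V|+|\theta|>\frac12$ at some $z_\omega$ is at most $e^n(C/n)^n$. The variable $\max_{R\le x\le3R}|U(x+iR)-U(iR)|$ has a Gaussian tail, and its law does not depend on $R$. Together with (6) and (7), this shows that almost surely, for large $n$,
$$
\big\|(e^{h(z_\omega)})_\omega\big\|_{\ell^p}\ge\exp\big(\sigma n+\beta^{-1/2}B_n-C\log n\big).\tag{8}
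$$

By (5), $e^{i\pi z}G$ is polynomially bounded in $\mathbb H$. Hence $h(z_\omega)\le\int P_\omega\log|G|$, where $P_\omega$ is the Poisson kernel at $z_\omega$. Again by (5), the part of this integral outside $J_n$ is at most $Cny_n/R$.

For $p<\infty$, apply Jensen's inequality to the function equal to $|G|^p$ on $J_n$ and to $1$ elsewhere:
$$
e^{ph(z_\omega)}\le C\int_{J_n}P_\omega|G|^p+Cy_n/R.
$$
Separation gives $\sum_\omega P_\omega\le C$, and $2^my_n\le R$. So the left side of (8) is at most $C(1+\|G\|_{L^p(J_n)})$. For $p=\infty$ this follows directly from the Poisson bound. The right side of (8) tends to infinity, so the lower bound follows. ∎

## 4. Proofs of Theorems 1 and 2

**Lemma 8.** *Assume (5) and $|\log w|\le C\mathcal L$. Then $X_j$ is a uniqueness set for $\mathcal B^p_w$ if and only if $(1+|x|)^{-j}wG\notin L^p(\mathbb R)$.*

*Proof.* Let $Q$ be the monic polynomial whose roots are the removed points. If $(1+|x|)^{-j}wG\in L^p$, then $G/Q$ belongs to $\mathcal B^p_w$ and vanishes on $X_j$.

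Conversely, let $0\ne f\in\mathcal B^p_w$ vanish on $X_j$. Dividing out finitely many zeros of $f$ gives an element of $\mathcal B^p$, and $\mathcal B^p\subset\mathcal B^\infty$ by Plancherel–Pólya. Hence $|f|\le e^{\pi|y|+C\mathcal L}$.

The entire function $fQ/G$ has exponential type [Le, Lecture 2]. By (5) it is polynomially bounded for $|y|\ge1$. By Phragmén–Lindelöf it is polynomially bounded in the remaining strip too. So it is a nonzero polynomial, and $wG/Q\in L^p$. ∎

*Proof of Theorem 2(a).* By Theorem 4, the $L^p$ norm of $(1+|x|)^{-j-s}G$ on $\pm J_n$ is
$$
\exp\big((\sigma(p)-j-s)n+\beta^{-1/2}B_n+O(\log n)\big).
$$
If $j+s>\sigma(p)$, this decays exponentially. If $j+s\le\sigma(p)$, it is unbounded, by the law of the iterated logarithm. Apply Lemma 8. ∎

*Proof of Theorem 1.* Apply Theorem 2(a) with $s=0$ to every rational $p$, to $p=\infty$, and to the countably many jump points of $\lfloor\sigma(p)\rfloor$. Any other $p$ lies between two rationals with the same value of $\lfloor\sigma\rfloor$. Since $\mathcal B^p$ increases with $p$, the claim follows. ∎

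*Proof of Theorem 2(b).* Kolmogorov's test [IM] says that the event "$B_t\le\sqrt t\,\phi(t)$ for all large $t$" has probability one if the integral converges, and probability zero otherwise. The functions $\phi\pm1/\phi$ are nondecreasing, and their integrals converge exactly when that of $\phi$ does. Also $\sqrt t/\phi(t)\ge ct^{1/4}$ for $t\ge1$.

Let $N_n$ be the logarithm of the $L^p$ norm of $(1+|x|)^{-j}wG$ on $J_n\cup(-J_n)$. If the integral converges, the test for $\phi-1/\phi$ and Theorem 4 give $N_n\le-cn^{1/4}$ for large $n$.

If it diverges, then $B_t>\sqrt t\,(\phi(t)+1/\phi(t))$ for arbitrarily large $t$. For such $t$ take $n=\lfloor t\rfloor-1$. Then $\log x\le t$ on $J_n$ and $B_n=B_t+O(\log n)$, so $N_n\ge cn^{1/4}$. Lemma 8 finishes both cases. ∎

## 5. Proof of Theorem 3

Fix a realization for which Lemmas 6 and 7 hold and Theorem 4 holds for all rational $p$. The rest of the argument is deterministic. Put
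$$
\Lambda=X\setminus\{x_1,\dots,x_k\},\qquad F=\frac G{\prod_{j\le k}(z-x_j)},\qquad g_\lambda=\frac{F(z)}{F'(\lambda)(z-\lambda)}.
$$

The plan is as follows. We replace $F$ by a function $W$ such that $W(x)/x$ fails to be square integrable only because of a sparse set. Cutting that set out analytically gives a function $f\in PW$. The residues of $g/W$ near the same set define a bounded functional of $g\in PW$. This functional detects that $f$ cannot be recovered from its Lagrange series.

### 5.1. Admissible functions

Call a real entire function $W$ *admissible* if:

- $|W|\le e^{\pi|y|+C\mathcal L}$ on $\mathbb C$;
- its zeros are real and simple, and distinct zeros satisfy $|\zeta-\zeta'|\ge e^{-C\mathcal L(\zeta)}$;
- $\log|W|-\pi y$ is tame.

By Lemmas 6 and 7, $G$ and $F$ are admissible. For admissible $W$, Hadamard's factorization gives
$$
\log\left|\frac{W(x+iy)}{W(x)}\right|=\frac12\sum_\zeta\log\Big(1+\frac{y^2}{(x-\zeta)^2}\Big).
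$$
Thus $|W(x+iy)|$ increases with $|y|$, and this remains true after dividing out a zero.

Comparing $y=1$ with $y=2$ and using (T1) gives $\sum_\zeta(1+(x-\zeta)^2)^{-1}=O(\mathcal L(x))$. Moreover $\log(1+t^{-2})\le C'\mathcal L/(1+t^2)$ when $|t|\ge e^{-C\mathcal L}$. Taking $y=1$, we conclude that
$$
\begin{aligned}
&|W'(\zeta)|\ge e^{-C\mathcal L(\zeta)^2}&&\text{at every zero }\zeta,\\
&|W(x)|\ge e^{-C\mathcal L(x)^2}&&\text{at some point }x\text{ of every unit interval.}
\end{aligned}\tag{9}
$$

We have $|F(x)/(x-\lambda)|\le(1+|\lambda|)\,|F(x+i)/(x+i)|$. The last function is in $L^2$ by Theorem 4, since $\sigma(2)<k+1$. So (9), applied to $F$, gives
$$
\|g_\lambda\|_2\le e^{C\mathcal L(\lambda)^2}.\tag{10}
$$

**Lemma 9.** *There are a nonempty $1$-separated set $S\subset\mathbb R\setminus\Lambda$ and masses $m_s>0$ such that, with $D(z)=\sum_{s\in S}m_s/(z-s)$:*

*(i) $\sum m_s\mathcal L(s)/(1+|s|)<\infty$ and $\sum m_s^2/F(s)^2<\infty$;*

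*(ii) $W=F/D$ is entire and admissible;*

*(iii) $\int_{-R}^R|W(x+i)|^q\,dx=O(R^{1+bq})$ for some $q>0$ and $b<\frac12$.*

*Proof.* Suppose first that $\beta\le2$, so $k\ge1$. Take $D=1/(z-x_1)$. Then (i) and (ii) are clear. Since $|W(x+i)|\le|G(x+i)|$, Theorem 4 with small $q$ gives (iii).

Now let $\beta>2$, so $F=G$. Put $\delta=1/(4\beta)$ and $\gamma=\frac12+\delta<1$.

*Choice of $S$.* With $R=e^n$, Theorem 4 gives $\int_{J_n}G^2=R^{1+8\delta+o(1)}$. Cut $J_n$ into intervals of length between $R^\delta$ and $2R^\delta$, and choose a maximum point $s$ of $|G|$ in each. Then $\sum G(s)^2\ge R^{1+7\delta+o(1)}$.

Discard the points with $|G(s)|<1$. Classify the others by the parity of their interval and by $\lfloor\log|G(s)|\rfloor$. By (5) there are $O(n)$ classes. So for large $n$ one class $S_n$, which is $R^\delta$-separated, satisfies
$$
|G|\ge H_n\ge1\text{ on }S_n,\qquad|S_n|\,H_n^2\ge R^{1+6\delta}
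$$
for some number $H_n$.

Let $S$ be the union of the $S_n$ over even $n\ge n_0$, where $n_0$ is large. For $s\in S_n$ set $\mu_s=R^\gamma/|S_n|$. Then $\sum_{S_n}\mu_s^2/G(s)^2\le R^{-4\delta}$, so (i) holds for the masses $\mu_s$.

*Moving the zeros into $X$.* The function $D_0=\sum\mu_s/(z-s)$ has one simple zero $\xi$ between any two consecutive points of $S$, and no other zeros.

Let $s\in S_n$ and $|x-s|\le R^{\delta/2}$. The term of $D_0(x)$ indexed by $s$ has modulus at least $\mu_sR^{-\delta/2}$. The other terms from $S_n$ contribute $O(\mu_snR^{-\delta})$. The other blocks contribute $O(R^{\gamma-1})=O(\mu_sR^{-\delta})$, because $|S_n|=O(R^{1-\delta})$. Hence $|\xi-s|\ge R^{\delta/2}$ for all $\xi$.

Let $\lambda(\xi)$ be a point of $X$ nearest to $\xi$. By Lemma 7, $|\lambda(\xi)-\xi|\le C\mathcal L(\xi)$. Compare each $\xi$ not adjacent to $s$ with its neighbour in $S$ on the side of $s$. For $s\in S_n$ and $n_0$ large this gives
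$$
\sum_\xi\frac{|\lambda(\xi)-\xi|}{|s-\xi|}\le CnR^{-\delta/2}+C\sum_{s'\in S\setminus\{s\}}\frac{\mathcal L(s')}{|s-s'|}\le C\big(nR^{-\delta/2}+n^2R^{-\delta}\big)\le\frac12.
$$
So $\lambda(\xi)$ lies in the same gap of $S$ as $\xi$. The product $Q(z)=\prod_\xi\frac{z-\lambda(\xi)}{z-\xi}$ converges, and its partial products lie in $[\frac12,2]$ on $S$.

If a sum $\sum\mu_s/(z-s)$ vanishes at $\xi$, then multiplying it by $\frac{z-\lambda}{z-\xi}$ just replaces each $\mu_s$ by $\mu_s\frac{s-\lambda}{s-\xi}$. By iteration and dominated convergence,
$$
D:=QD_0=\sum_s\frac{m_s}{z-s},\qquad m_s=Q(s)\mu_s\in[\tfrac12\mu_s,2\mu_s].
$$
Thus (i) holds. The zeros of $D$ are the points $\lambda(\xi)\in X$, and they are simple.

*Proof of (ii).* The function $W=G/D$ is entire, with simple zeros contained in $S\cup X$. They are separated as required, because $|G(s)|\ge1$ and $|G'|\le e^{C\mathcal L}$ on $\mathbb R$. Since $D$ maps $\mathbb H$ into the lower half-plane, $\log|D|$ is tame.

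Also $|D|\ge|\operatorname{Im}D|\ge c|y|/(1+|z|)^2$, so $|W|\le e^{\pi|y|+C\mathcal L}/|y|$. To remove the factor $1/|y|$, apply the maximum principle to $((z-a)^2-1)W(z)$ on $|z-a|\le1$, for real $a$. On the boundary circle, $|(z-a)^2-1|=2|y|$.

*Proof of (iii).* For all large $R$ we have $|D(iR)|\ge|\operatorname{Im}D(iR)|\ge cR^{\gamma-1}$. The positive harmonic function $\operatorname{Re}\,(iD)^{-1/2}$ is comparable to $|D|^{-1/2}$. The Poisson inequality in $\{y>1\}$ therefore gives
$$
\frac1R\int_{-R}^R|D(x+i)|^{-1/2}dx\le CR^{(1-\gamma)/2}.
$$
Take $q=\frac18$. By Cauchy–Schwarz, Jensen's inequality and Theorem 4 with $p=2q$,
$$
\frac1R\int_{-R}^R|W(x+i)|^q\,dx\le R^{\,q(1-\gamma+q/\beta)+o(1)}.
$$
Here $1-\gamma+q/\beta=\frac12-\frac\delta2<\frac12$. ∎

### 5.2. The sparse set

Fix $S$, $D$ and $W$ from Lemma 9. The zero set of $W$ is
$$
Z=S\cup\{\lambda\in\Lambda:D(\lambda)\ne0\}.
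$$
We have $W'(s)=F(s)/m_s$ on $S$, and $W'(\lambda)=F'(\lambda)/D(\lambda)$ on $Z\setminus S$.

Put $u(x)=\log|W(x\pm i)|$ and define the increasing sets
$$
A_j=\{x\in\mathbb R:\ u(x)\ge(\tfrac12-j\varepsilon)\mathcal L(x)\},\qquad j=1,\dots,5.
$$
By (iii) and Chebyshev's inequality, we can fix $\varepsilon>0$ so small that $A_5\cap\{R\le|x|\le2R\}$ has measure $O(R^{1-11\varepsilon})$. Then
$$
\int_{A_5}\Big(\frac1{|W(x+i)|^2}+\frac1{1+|x|}\Big)dx<\infty.\tag{11}
$$

Call a function *negligible* on $E\subset\mathbb R$ if it is $O(e^{-c\mathcal L(x)^3})$ for $x\in E$. For entire functions we require this uniformly in $|y|\le1$. Multiplication by $e^{C\mathcal L^2}$ preserves negligibility. Negligible sequences on $Z$ or $\Lambda$ are summable, since these sets have $O(R)$ points in $[-R,R]$.

Choose functions $\varphi_-,\varphi_+$ of Gevrey class 2, supported in $[-4,1]$ and $[-1,4]$ respectively, whose sum equals $1$ near $[-\pi,\pi]$. Put
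$$
K_\pm(z)=\frac1{2\pi}\int\varphi_\pm(t)e^{itz}\,dt,\qquad K=K_-+K_+.
$$
Then $\int K=1$, and $|K_\pm(x+iy)|\le Ce^{-c\sqrt{|x|}}$ for $|y|\le1$.

By (T2), (T3) and telescoping over nested halved intervals,
$$
|u(x')-u(x)|\le C\sqrt{\mathcal L(x)}\,\log(2\mathcal L(x))=o(\mathcal L(x))\qquad\text{if }|x'-x|\le\mathcal L(x)^6.
$$
Splitting a convolution at distance $\mathcal L(x)^6$ therefore gives the following rule, for $K$ and likewise for $K_\pm$.

> **(N)** Let $\psi$ be polynomially bounded. If $\psi$ is negligible on $A_{j+1}$, then $K*\psi$ is negligible on $A_j$. If $\psi$ is negligible off $A_j$, then $K*\psi$ is negligible off $A_{j+1}$.

### 5.3. An analytic cut-off

**Lemma 10.** *There is $\Psi\in H^\infty(\mathbb H)$ such that, almost everywhere on $\mathbb R$, $1-\Psi$ is negligible on $A_1$ and $\Psi$ is negligible off $A_2$.*

*Proof.* Put $u_0=u-(\frac12-\frac32\varepsilon)\mathcal L$ and $v=u_0/\sqrt{\mathcal L}$. For an interval $I$, let $\mathcal L_I=\max_I\mathcal L$. The mean of $\mathcal L_I-\mathcal L$ over $I$ is bounded uniformly in $I$. Hence $u_0$ satisfies (T3). Since $|u_0|\le C\mathcal L$, we also have
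$$
\big|v-u_0/\sqrt{\mathcal L_I}\big|\le C(\mathcal L_I-\mathcal L)\quad\text{on }I.
$$
It follows that $v\in\mathrm{BMO}(\mathbb R)$.

By the Fefferman–Stein decomposition [Ga, Chapter VI], $v$ is the sum of a bounded function and the conjugate of a bounded function. So there is a holomorphic $H$ on $\mathbb H$ with bounded imaginary part and with $\operatorname{Re}H-v\in L^\infty(\mathbb R)$.

Let $\Theta(\zeta)=c\int_{-\infty}^\zeta e^{-t^6}dt$, normalized by $\Theta(+\infty)=1$. In any horizontal strip $\Theta$ is bounded, and it approaches its limits $0$ and $1$ at rate $O(e^{-(\operatorname{Re}\zeta)^6/2})$. We have $v\ge\frac\varepsilon2\sqrt{\mathcal L}$ on $A_1$ and $v\le-\frac\varepsilon2\sqrt{\mathcal L}$ off $A_2$. So $\Psi=\Theta\circ H$ has the required properties. ∎

Fix $s_0\in S$ and set
$$
W_0=\frac W{z-s_0},\qquad r=K_-*(W_0\Psi)+K_+*(W_0\overline\Psi),\qquad f=W_0-r.
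$$

The function $e^{i\pi z}W_0\Psi$ is holomorphic and polynomially bounded in $\mathbb H$. So $W_0\Psi$ has spectrum in $[-\pi,\infty)$, and its complex conjugate has spectrum in $(-\infty,\pi]$. Therefore $r$, like $W_0$, has spectrum in $[-\pi,\pi]$. Since $K*W_0=W_0$,
$$
f=K_-*\big(W_0(1-\Psi)\big)+K_+*\big(W_0(1-\overline\Psi)\big).
$$
On $A_1$ the function $W_0(1-\Psi)$ is negligible. Off $A_1$ we have $|W_0(x)|\le|W_0(x+i)|\le C(1+|x|)^{-1/2-\varepsilon}$. Hence $f\in L^2$. Using also (N), we obtain
$$
f\in PW,\qquad|r|\le e^{\pi|y|+C\mathcal L},\qquad r\text{ is negligible off }A_3.\tag{12}
$$

### 5.4. The functional

Let $\chi=K*\mathbf 1_{A_4}$. It is entire and bounded for $|y|\le1$. By (N), $1-\chi$ is negligible on $A_3$, and $\chi$ is negligible off $A_5$.

Write $\oint=\frac1{2\pi i}\big(\int_{\mathbb R-i}-\int_{\mathbb R+i}\big)$. For $g\in PW$ define
$$
T(g)=\oint\frac{\chi g}W\,dz+\sum_{s\in S}\frac{(1-\chi(s))\,g(s)}{W'(s)}.
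$$
By (11) and (T1), $\chi/W$ is square integrable on both lines. By Lemma 9(i), $\sum_S|W'(s)|^{-2}<\infty$, and $S$ is separated. So the Plancherel–Pólya inequality shows that $T$ is bounded on $PW$.

**The value on $g_\lambda$.** We have $F'(\lambda)g_\lambda/W=D(z)/(z-\lambda)$. Lemma 9(i) allows termwise integration, and gives
$$
F'(\lambda)T(g_\lambda)=\sum_sm_s\frac{\chi(s)-\chi(\lambda)}{s-\lambda}+\sum_sm_s\frac{1-\chi(s)}{s-\lambda}=-(1-\chi(\lambda))D(\lambda).
$$
Thus
$$
T(g_\lambda)=-\frac{1-\chi(\lambda)}{W'(\lambda)}\quad(\lambda\in\Lambda\cap Z),\qquad T(g_\lambda)=0\quad(\lambda\in\Lambda\setminus Z).\tag{13}
$$

**The value on $f$.** Write
$$
\frac{\chi f}W=\frac\chi{z-s_0}+\frac{(1-\chi)r}W-\frac rW.
$$

The first term is integrable on both lines by (11), and it contributes $\chi(s_0)$.

The function $(1-\chi)r$ is negligible on all of $\mathbb R$. Apply the residue theorem to the second term, on rectangles whose vertical sides pass through the points given by (9). This term contributes the absolutely convergent sum $\sum_{\zeta\in Z}(1-\chi(\zeta))r(\zeta)/W'(\zeta)$.

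The third term is integrable on both lines, because all the other terms in the identity are. By (12) and (T1), it is holomorphic and polynomially bounded for $|y|\ge1$. For large $N$ and all $\tau>0$, Cauchy's theorem gives
$$
\int_{\mathbb R\pm i}(1\mp i\tau z)^{-N}\,\frac rW\,dz=0.
$$
Letting $\tau\to0$ and using dominated convergence shows that the third term contributes $0$.

Finally, $r=-f$ on $Z\setminus\{s_0\}$, and $r(s_0)=W'(s_0)-f(s_0)$. Hence
$$
\oint\frac{\chi f}W\,dz=1-\sum_{\zeta\in Z}\frac{(1-\chi(\zeta))f(\zeta)}{W'(\zeta)}.
$$
Together with (13), this gives
$$
T(f)=1+\sum_{\lambda\in\Lambda}f(\lambda)\,T(g_\lambda).\tag{14}
$$

### 5.5. The partition

Let $\Lambda_2=(\Lambda\cap Z)\setminus A_3$ and $\Lambda_1=\Lambda\setminus\Lambda_2$. On $\Lambda_2$ the values $f(\lambda)=-r(\lambda)$ are negligible by (12). On $\Lambda_1$ the values $T(g_\lambda)$ are negligible by (9) and (13). In view of (10), the series
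$$
f_1=f-\sum_{\lambda\in\Lambda_2}f(\lambda)g_\lambda,\qquad T_1(g)=T(g)-\sum_{\lambda\in\Lambda_1}T(g_\lambda)\,g(\lambda)
$$
converge absolutely in $PW$ and in its dual, respectively.

By construction, $f_1$ vanishes on $\Lambda_2$, and $T_1$ vanishes on $E=\overline{\operatorname{span}}\{g_\lambda:\lambda\in\Lambda_1\}$. Since $f_1=f$ on $\Lambda_1$, identity (14) gives
$$
T_1(f_1)=T(f)-\sum_{\lambda\in\Lambda}f(\lambda)T(g_\lambda)=1.
$$
So $f_1\notin E$.

All elements of $E$ vanish on $\Lambda_2$. Hence the component of $f_1$ orthogonal to $E$ is a nonzero function that vanishes on $\Lambda_2$. It is orthogonal to $\{g_\lambda\}_{\Lambda_1}\cup\{\kappa_\lambda\}_{\Lambda_2}$, so this system is incomplete. Theorem 3 is proved. ∎
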